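\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm, enumerate, hyperref}

\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{pg}[subsection]{}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
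\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}

\title[Brauer Groups of Algebraic Stacks]{Brauer Groups of Algebraic Stacks in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\Br=\Br'$ for every quasi-compact quasi-separated algebraic stack of positive characteristic which has affine stabilizers and the resolution property. In particular, in characteristic $p$, Gabber's theorem holds equivariantly for linearized actions of arbitrary affine algebraic groups on quasi-projective schemes. No smoothness, tameness, or reductivity is assumed. The main step is to show that, in positive characteristic, representability by an Azumaya algebra descends along torsors under vector bundles.
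\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\begin{pg}
Let $X$ be a quasi-compact algebraic stack. The group $\Br(X)$ of classes of Azumaya algebras embeds in the torsion subgroup $\Br'(X)$ of $\HH^2(X,\Gm)$, and Grothendieck \cite{Gro} asked, for schemes, when the two agree. Gabber proved that they do for affine schemes \cite{Gab}, and later for schemes with an ample line bundle; see \cite{dJ}. Equality can fail for non-separated schemes \cite{EHKV}. It holds for all quasi-compact quasi-separated schemes if one allows derived Azumaya algebras \cite{Toen}, but this does not produce an Azumaya algebra in the classical sense.

A line bundle on a quasi-compact scheme is ample exactly when the associated $\Gm$-torsor is quasi-affine. The corresponding condition on a stack is that some $\GL_n$-torsor over it is quasi-affine. By the theorem of Totaro and Gross, this amounts to having affine stabilizers and the resolution property. The natural form of Gabber's theorem for stacks therefore asserts that $\Br=\Br'$ under these two hypotheses. We prove it in positive characteristic:
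\end{pg}

\begin{theorem}\label{main}
Let $X$ be a quasi-compact quasi-separated algebraic stack of positive characteristic. If $X$ has affine stabilizers and the resolution property, then $\Br(X)=\Br'(X)$.
\end{theorem}

\begin{remark}
We say that $X$ is \emph{of positive characteristic} if some positive integer is zero in $\Gamma(X,\calO_X)$. The \emph{resolution property} means that every quasi-coherent sheaf is a quotient of a direct sum of vector bundles. There is no restriction on the order of the Brauer class. The hypothesis on stabilizers cannot be dropped: if $E$ is an elliptic curve over an algebraically closed field, then $BE$ has the resolution property and $\Br(BE)=0$, whereas torsion extensions of $E$ by $\Gm$ give nonzero elements of $\Br'(BE)$ (cf.\ \cite{Shin}).
\end{remark}

\begin{remark}
Beyond the theorems of Gabber, the closest earlier results known to us are the following:
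\begin{enumerate}[(i)]
\item Schr\"oer \cite{Sch} treats separated geometrically normal surfaces, and Mathur \cite{Mat} treats separated tame stacks of finite type over a field which are curves or normal surfaces.
\item Kresch--Vistoli \cite{KV} treat smooth separated generically tame Deligne--Mumford stacks with quasi-projective coarse space, by constructing finite flat covers by quasi-projective schemes. No such cover exists when some stabilizer has positive dimension.
\item Shin \cite{Shin} studies the question for several classes of classifying stacks.
\item De Jong--Lieblich--Shin \cite{dJLS} use the resolution property and Jouanolou devices to study locally free twisted sheaves of infinite rank.
\end{enumerate}
Of the known cases of $\Br=\Br'$, our proof uses only that of affine schemes.
\end{remark}

\begin{example}
Let $k$ be a field of characteristic $p>0$.
\begin{enumerate}[(i)]
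\item Let $G$ be an affine group scheme of finite type over $k$, acting on a quasi-projective scheme $Y$ with a $G$-linearized ample line bundle. Then \ref{main} applies to $[Y/G]$, so every torsion class in $\HH^2([Y/G],\Gm)$ comes from a $G$-equivariant Azumaya algebra on $Y$. Here $Y$ may be singular or non-reduced, and $G$ need not be smooth or reductive.
\item For trivial stabilizers, \ref{main} applies to schemes with an ample family of line bundles. It thus answers Grothendieck's question for all smooth separated varieties over $k$ (see \cite[II.2.2]{SGA6}).
\end{enumerate}
\end{example}

\begin{pg}
By passing to a flag bundle and then to two affine bundles, as in Jouanolou's trick \cite{Jou}, one can replace $X$ by the quotient of an affine scheme by a torus. We will handle such quotients by reduction to the affine case. The problem is to come back to $X$, since the direct image of a vector bundle along an affine bundle has infinite rank. The following result, which is the heart of the proof, solves this problem:
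\end{pg}

\begin{theorem}\label{affine descent}
Let $X$ be a noetherian stack satisfying the hypotheses of \emph{\ref{main}}, and let $W\rightarrow X$ be a torsor under a vector bundle. A class $\alpha\in\HH^2(X,\Gm)$ belongs to $\Br(X)$ if and only if its pullback belongs to $\Br(W)$.
\end{theorem}

\begin{pg}
Suppose that $W\rightarrow X$ has relative dimension one, with local coordinate $t$, and let $P$ be a twisted vector bundle on $W$. Locally on $X$, the quotient $P/t^NP$ is a twisted vector bundle, but it depends on $t$. We show that when $N$ is a large power of $p$, it is an extension of two sheaves which do not depend on $t$, and that the local isomorphism class of this extension does not depend on $t$ either. The only obstruction to gluing is then a class in the second cohomology of a coherent sheaf. We remove it by tensoring with a vector bundle:
\end{pg}

\begin{theorem}\label{killing}
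Let $X$ be a noetherian stack satisfying the hypotheses of \emph{\ref{main}}, let $\calC$ be a quasi-coherent sheaf on $X$, and let $\xi\in\HH^2(X,\calC)$. Then there exists a vector bundle $F$ on $X$ of everywhere positive rank such that $\xi\otimes\id_F=0$ in $\HH^2(X,\calC\otimes\sEnd(F))$.
\end{theorem}

\begin{remark}
We make no claim about \ref{main} in characteristic zero, where \ref{affine descent} and \ref{killing} are both false. For \ref{killing}, take traces. For \ref{affine descent}, let $X=B\Ga^2$ over $\bbQ[\epsilon]/(\epsilon^2)$ and let $W=\Spec\bbQ[\epsilon]/(\epsilon^2)$. The summand $\HH^2(\Ga^2,\bbQ\epsilon)\simeq\bbQ$ of $\HH^2(X,\Gm)$ is torsion-free and vanishes on $W$.
\end{remark}

\subsection{Outline of the paper}
Section \ref{Sec: twisted} recalls twisted sheaves and records two reduction steps. Sections \ref{Sec: degree two} and \ref{Sec: affine} contain the proofs of \ref{killing} and \ref{affine descent}, respectively. In Section \ref{Sec: tori}, we treat quotients of affine schemes by split tori. In Section \ref{Sec: main}, we prove \ref{main} and give an application to gerbes.

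\subsection{Conventions}
Vector bundles have finite rank. Cohomology of stacks is taken in the fppf topology; for $\Gm$ and for quasi-coherent sheaves, it agrees with lisse-\'etale cohomology. We write $D(M)$ for the diagonalizable group scheme with character group $M$. A stack of positive characteristic is a finite disjoint union of stacks over rings $\bbZ/p^a$, so in the proofs we work over one such ring.

\section{Twisted Vector Bundles}\label{Sec: twisted}
This section fixes terminology and collects some standard facts.

\begin{pg}
Let $X$ be a quasi-compact algebraic stack and let $\calX\rightarrow X$ be a $\Gm$-gerbe with class $\alpha$. An \emph{$\alpha$-twisted sheaf on $X$} is a quasi-coherent sheaf on $\calX$ on which $\Gm$ acts with weight one. For a morphism $Y\rightarrow X$, we write $\alpha_Y$ for the pullback of $\alpha$; pullbacks and direct images of twisted sheaves are formed along $\calX\times_XY\rightarrow\calX$. Twisted sheaves satisfy flat descent, and a trivialization of the gerbe identifies them with quasi-coherent sheaves. If $X$ is noetherian, the sheaf of homomorphisms between two coherent twisted sheaves has weight zero, so it is a coherent sheaf on $X$.

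The class $\alpha$ lies in $\Br(X)$ if and only if there exists an $\alpha$-twisted vector bundle of everywhere positive rank; the Azumaya algebra is its sheaf of endomorphisms (see \cite{dJ, Mat}). In this case we say that $\alpha$ is \emph{Azumaya}.
\end{pg}

\begin{pg}\label{basic}
A stack is \emph{basic} if it is isomorphic to $[U/\GL_n]$ for some quasi-affine scheme $U$. According to Totaro \cite{Tot} and Gross \cite[Theorem A]{Gross}, a quasi-compact quasi-separated algebraic stack is basic if and only if it has affine stabilizers and the resolution property. Basic stacks have affine diagonal.

Suppose that $X$ is basic and that $f:Y\rightarrow X$ is representable and admits a relatively ample line bundle $L$. Then $Y$ is basic, because the sheaves $f^\ast E\otimes L^{\otimes m}$, for vector bundles $E$ on $X$ and $m\in\bbZ$, generate the quasi-coherent sheaves on $Y$. This applies to affine morphisms and to flag bundles.

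The next lemma is well known; compare \cite[II, Lemma 4]{Gab} and \cite[2.13]{EHKV}.
\end{pg}

\begin{lemma}\label{projective descent}
Let $f:Y\rightarrow X$ be a representable, proper, flat, and surjective morphism of noetherian algebraic stacks which admits a relatively ample line bundle $L$. Let $\alpha\in\HH^2(X,\Gm)$. If $\alpha_Y$ is Azumaya, then so is $\alpha$.
\end{lemma}
\begin{proof}
Let $P$ be an $\alpha_Y$-twisted vector bundle of everywhere positive rank. We claim that $f_\ast(P\otimes L^{\otimes m})$ is locally free of everywhere positive rank for $m\gg0$. This can be checked on an affine smooth cover of $X$ which trivializes $\alpha$, where it follows from Serre's theorems and from cohomology and base change.
\end{proof}

\begin{pg}\label{limits}
The functor $\HH^q(-,\Gm)$ carries cofiltered limits of quasi-compact quasi-separated algebraic stacks with affine transition morphisms to colimits. This follows from the case of algebraic spaces and the descent spectral sequence of a smooth cover.
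\end{pg}

\begin{lemma}\label{approximation}
Let $X$ be a basic stack over $\bbZ/p^a$ and let $\alpha\in\Br'(X)$. Then $\alpha$ is pulled back from a torsion class on a stack $[U/\GL_n]$, where $U=\Spec A-V(J)$ for a finitely generated $\bbZ/p^a$-algebra $A$ with an action of $\GL_n$ and a finitely generated subrepresentation $J\subseteq A$.
\end{lemma}
\begin{proof}
Write $X=[U_\infty/\GL_n]$ with $U_\infty$ quasi-affine, and set $A_\infty=\Gamma(U_\infty,\calO)$. Then $U_\infty$ is an invariant quasi-compact open subscheme of $\Spec A_\infty$. Since $\GL_n$ is smooth, the radical ideal of the complement is a subrepresentation. Every representation is the union of its finitely generated subrepresentations, so the complement is $V(J)$ for one such $J$. Likewise, $A_\infty$ is the filtered union of its finitely generated invariant subalgebras $A\supseteq J$. Then $X$ is the limit of the stacks $[(\Spec A-V(J))/\GL_n]$ along affine transition morphisms, and we conclude by \ref{limits}.
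\end{proof}

\section{Cohomology Classes of Degree Two}\label{Sec: degree two}
In this section we prove \ref{killing}. We first show that the given class vanishes on a torsor under a product of general linear groups. We then use Steinberg modules to replace the coordinate ring of the group by a matrix algebra.

\begin{pg}
We begin by expressing cohomology classes in terms of extensions of vector bundles. The resolution property is used in a similar way in \cite{BHM}.
\end{pg}

\begin{lemma}\label{cup square}
Let $X$ be a basic stack, let $\calC$ be a quasi-coherent sheaf, and let $\xi\in\HH^2(X,\calC)$. Then there exist a vector bundle $C$, a class $\eta\in\HH^1(X,C)$, and a morphism $C\otimes C\rightarrow\calC$ which carries $\eta\cup\eta$ to $\xi$.
\end{lemma}
\begin{proof}
We first observe that any class in $\HH^1(X,\calD)$, with $\calD$ quasi-coherent, is the image of a class with coefficients in a vector bundle. Indeed, represent it by an extension $0\rightarrow\calD\rightarrow\calD'\rightarrow\calO_X\rightarrow0$. There is a vector bundle $E$ and a morphism $E\rightarrow\calD'$ such that $E\rightarrow\calO_X$ is surjective. The kernel of this surjection is a vector bundle, and $\calD'$ is a pushout of the extension $E$.

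Choose a smooth surjection $v:V\rightarrow X$ with $V$ affine. Since $v$ is affine, $v_\ast v^\ast\calC$ has no higher cohomology. Let $\varepsilon\in\Ext^1(\calD,\calC)$ be the class of the exact sequence
$$
0\rightarrow\calC\rightarrow v_\ast v^\ast\calC\rightarrow\calD\rightarrow0.
$$
Then $\xi$ is the Yoneda product of $\varepsilon$ with a class in $\HH^1(X,\calD)$. By the observation, the latter is the image of some $\eta_1\in\HH^1(X,C_1)$ under a morphism $g:C_1\rightarrow\calD$ from a vector bundle. Similarly, the class
$$
g^\ast\varepsilon\in\Ext^1(C_1,\calC)=\HH^1(X,C_1^\vee\otimes\calC)
$$
is the image of some $\eta_2\in\HH^1(X,C_2)$ under a morphism $C_2\rightarrow C_1^\vee\otimes\calC$ from a vector bundle. The adjoint morphism $C_2\otimes C_1\rightarrow\calC$ carries $\eta_2\cup\eta_1$ to $\pm\xi$. Take $C=C_1\oplus C_2$ and $\eta=(\eta_1,\eta_2)$.
\end{proof}

\begin{pg}
The following is a special case of the vanishing theorem of Peskine--Szpiro \cite[III.4.1]{PS}. We recall the proof.
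\end{pg}

\begin{lemma}\label{matrices}
Let $r\geq1$, and let $\Sigma$ be the scheme over $\bbZ/p^a$ of $(r+1)\times r$ matrices of rank $r$. Then $\HH^2(\Sigma,\calO_\Sigma)=0$.
\end{lemma}
\begin{proof}
Filtering $\calO_\Sigma$ by powers of $p$, we may assume that $a=1$. Let $R$ be the polynomial ring over $\bbF_p$ on the entries of the matrix, and let $I$ be the ideal of maximal minors. The module $R/I$ has the Hilbert--Burch resolution $0\rightarrow R^r\rightarrow R^{r+1}\rightarrow R$. Since Frobenius is flat on $R$, each $R/I^{[p^j]}$ also has projective dimension at most two. Hence
\[
\HH^2(\Sigma,\calO_\Sigma)=\HH^3_I(R)=\colim_j\Ext^3_R(R/I^{[p^j]},R)=0.\qedhere
\]
\end{proof}

\begin{pg}
The use of Steinberg modules in the next lemma goes back to Cline--Parshall--Scott--van der Kallen \cite{CPSK}.
\end{pg}

\begin{lemma}\label{Steinberg}
Let $G$ be a finite product of general linear groups over $\bbZ$, and let $V$ be a finitely generated subrepresentation of the regular representation $\bbZ[G]$ which contains $1$. Then there exist a representation $S$ of $G$ on a nonzero finite free $\bbZ$-module and an equivariant map $V\rightarrow\End(S)/p^a$ which carries $1$ to the identity.
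\end{lemma}
\begin{proof}
Evaluation at the identity splits $\bbZ\rightarrow V$ as a map of abelian groups, so $V/\bbZ$ is free. For a given $S$, the obstruction to the existence of the map lies in $\HH^1(G,(V/\bbZ)^\vee\otimes\End(S)/p^a)$. Put $V'=(V/\bbZ)^\vee/p$ and $\overline{S}=S/p$. Filtering by powers of $p$, we see that it suffices to arrange that
$$
\Ext^1_{G_{\bbF_p}}(\overline{S},V'\otimes\overline{S})=0.
$$

Let $\rho$ be a weight which pairs to $1$ with every simple coroot. Choose a power $q$ of $p$ so large that, for $\lambda=(q-1)\rho$, the weight $\lambda+\mu$ is dominant for every weight $\mu$ of $V'$. Let $S$ be the induced module $\HH^0(\lambda)$ over $\bbZ$. By Kempf's vanishing theorem \cite[II.4.5]{Jan}, $\overline{S}$ is the induced module over $\bbF_p$. This is a Steinberg module, so it is simple and coincides with the Weyl module of highest weight $\lambda$ \cite[II.3.18, II.3.19]{Jan}. By the tensor identity and Kempf's theorem, $V'\otimes\overline{S}$ has a filtration with quotients $\HH^0(\lambda+\mu)$. The desired vanishing follows, because there are no higher extensions of a Weyl module by an induced module \cite[II.4.13]{Jan}.
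\end{proof}

\begin{proof}[Proof of \emph{\ref{killing}}]
We may assume that $X$ is connected and lies over $\bbZ/p^a$, and that $\xi\neq0$. Choose $C$ and $\eta$ as in \ref{cup square}. Let $r\geq1$ be the rank of $C$, and let
$$
0\rightarrow C\rightarrow E\rightarrow\calO_X\rightarrow0
$$
be an extension with class $\eta$. Put $G=\GL_r\times\GL_{r+1}$, and let $h:X'\rightarrow X$ be the $G$-torsor of trivializations of $C$ and $E$.

On $X'$, the inclusion $C\rightarrow E$ is a matrix of rank $r$, so it defines a morphism $\mu:X'\rightarrow\Sigma$. The universal matrix and its signed maximal minors form an exact sequence
$$
0\rightarrow\calO_\Sigma^r\rightarrow\calO_\Sigma^{r+1}\rightarrow\calO_\Sigma\rightarrow0,
$$
whose class we denote by $\eta_\Sigma$. The pullbacks of these two sequences to $X'$ have the same first map, so their second maps differ by a unit. Hence $h^\ast\eta$ is a unit multiple of $\mu^\ast\eta_\Sigma$. By \ref{matrices} we have $\eta_\Sigma\cup\eta_\Sigma=0$, and therefore $h^\ast\xi=0$.

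Since $h$ is affine, this means that $\xi\otimes1=0$ in $\HH^2(X,\calC\otimes h_\ast\calO_{X'})$. For a representation $V$ of $G$, let $V_X$ denote the associated sheaf on $X$. The sheaf $h_\ast\calO_{X'}=\bbZ[G]_X$ is the filtered colimit of the $V_X$, for $V$ as in \ref{Steinberg}. Cohomology commutes with filtered colimits, so $\xi\otimes1=0$ in $\HH^2(X,\calC\otimes V_X)$ for one such $V$. Choose $S$ as in \ref{Steinberg} and put $F=S_X$. Since $p^a=0$ on $X$, we obtain a morphism $V_X\rightarrow\sEnd(F)$ which carries $1$ to $\id_F$. Thus $\xi\otimes\id_F=0$.
\end{proof}

\section{Descent along Affine Bundles}\label{Sec: affine}
Our aim in this section is to prove \ref{affine descent}. We start from a computation with projective modules over a polynomial ring. It is in the spirit of Farrell's observation \cite{Far} that a Nil class is killed by the transfer along $t\mapsto t^N$ for $N\gg0$.

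\begin{pg}\label{setup}
Let $R$ be a ring, let $e$ be an idempotent $k\times k$ matrix over $R[t]$, and let $P\subseteq R[t]^k$ be its image. The \emph{degree} of a vector is the largest degree of its entries. Let $Q_0\subseteq P$ be an $R$-submodule, and put $Q_j=\sum_{i=0}^jt^iQ_0$. Suppose that $c\geq1$ is an integer satisfying the following condition:
\begin{itemize}
\item[$(\ast)$] The entries of $e$ and the elements of $Q_0$ have degree at most $c$, and the columns of $e$ lie in $Q_c$.
\end{itemize}
Then the elements of $Q_j$ have degree at most $j+c$. Conversely, if $s\in P$ has degree at most $j$, then $s=es$ lies in $Q_{j+c}$.

Fix $N\geq6c$, and put
$$
Q'=Q_{N-2c},\qquad Q=Q_{N+c}.
$$
We say that $f\in R[t]$ is \emph{admissible} if $f-t^N$ has degree at most $N-6c$.
\end{pg}

\begin{lemma}\label{local extension}
In the situation of \emph{\ref{setup}}, the submodule $K=Q'+(Q\cap fP)$ of $Q$ is the same for all admissible $f$. For each admissible $f$, the natural map $Q\rightarrow P/fP$ is surjective and induces an exact sequence of $R$-modules
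$$
0\rightarrow Q'\rightarrow P/fP\rightarrow Q/K\rightarrow0.
$$
Any two of these extensions are isomorphic by an isomorphism which is the identity on $Q'$ and on $Q/K$.
\end{lemma}
\begin{proof}
Let $f$ be admissible. Since $f$ is monic of degree $N$, each $s\in P$ can be written uniquely as $s=fg+w$ with $g,w\in R[t]^k$ and $\deg w<N$. Applying $e$ gives
$$
s=f\cdot eg+ew.
$$
We have $ew\in Q$ by $(\ast)$, so $Q\rightarrow P/fP$ is surjective. The elements of $Q'$ have degree less than $N$, so $Q'\rightarrow P/fP$ is injective. This gives the exact sequence, with $K_f=Q'+(Q\cap fP)$ in place of $K$.

Let $f'$ be another admissible polynomial. The assignment $s\mapsto ew$ is $R$-linear and vanishes on $fP$, so it defines a map $\varphi:P/fP\rightarrow P/f'P$. By the displayed formula,
$$
\varphi(s\bmod fP)=s-(f-f')\,eg\mod f'P.
$$
If $s\in Q'$, then $g=0$, so $\varphi$ is the identity on $Q'$. If $s\in Q$, then $\deg s\leq N+2c$, so $\deg g\leq2c$ and $\deg eg\leq3c$. Therefore $(f-f')\,eg$ is an element of $P$ of degree at most $N-3c$, and so lies in $Q'$. In other words, modulo $Q'$, the map $\varphi$ is compatible with the surjections from $Q$. It follows that $K_f\subseteq K_{f'}$, and equality holds by symmetry. It also follows that $\varphi$ induces the identity on $Q/K$, so that $\varphi$ is an isomorphism of extensions.
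\end{proof}

\begin{proposition}\label{rank one}
The conclusion of \emph{\ref{affine descent}} holds if $\pi:W\rightarrow X$ is a torsor under a line bundle.
\end{proposition}
\begin{proof}
We may assume that $X$ lies over $\bbZ/p^a$. Suppose that there is an $\alpha_W$-twisted vector bundle of everywhere positive rank, and let $\calP$ be its direct image under $\pi$. This is an $\alpha$-twisted sheaf and a module of finite type over $\pi_\ast\calO_W$. Since it is the union of its coherent subsheaves, it is generated over $\pi_\ast\calO_W$ by a coherent twisted subsheaf $\calQ_0$.

Locally on $X$, the algebra $\pi_\ast\calO_W$ is a polynomial ring on a coordinate $t$ which is well defined up to substitutions $t\mapsto u(t+y)$, where $u$ and $y$ are functions on the base and $u$ is a unit. Its filtration by degree is therefore globally defined. Let $\calQ_j\subseteq\calP$ be the product of $\calQ_0$ with the part of degree at most $j$. It is a coherent twisted sheaf.

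Choose a smooth surjection $V_0=\Spec R_0\rightarrow X$ over which we have a trivialization of the gerbe and a coordinate $t$. Let $V_\bullet=\Spec R_\bullet$ be its \v{C}ech nerve; its terms are affine because $X$ has affine diagonal. On $V_0$, the sheaf $\calP$ is a finitely generated projective $R_0[t]$-module, which we write as the image of an idempotent matrix $e$. Choose $c$ satisfying condition $(\ast)$ of \ref{setup} for the submodule given by $\calQ_0$. The same $c$ works after any flat base change $R_0\rightarrow R$.

For $0<i<p^j$, the binomial coefficient $\binom{p^j}{i}$ has $p$-adic valuation $j-v_p(i)$. We can therefore choose a power $N\geq6c$ of $p$ such that $p^a$ divides $\binom{N}{i}$ for $0<i<6c$. Then $(t+y)^N$ is admissible for every element $y$ of every $R_0$-algebra. Put $\calQ'=\calQ_{N-2c}$ and $\calQ=\calQ_{N+c}$.

Consider the following twisted sheaves on $V_0$:
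$$
K=\calQ'|_{V_0}+\big(\calQ|_{V_0}\cap t^N\calP|_{V_0}\big),\qquad H=\calP|_{V_0}/t^N\calP|_{V_0}.
$$
Note that $H$ is locally free of finite and everywhere positive rank. Regard $R_1$ as an $R_0$-algebra through the first projection. The second pullback of $t$ to $V_1$ has the form $u(t+y)$. The two pullbacks of $K$ and $H$ are thus obtained from the admissible polynomials $t^N$ and $(t+y)^N$. By \ref{local extension} over $R_1$, the two pullbacks of $K$ agree as subsheaves of $\calQ|_{V_1}$, so $K$ descends to a subsheaf $\calK\subseteq\calQ$. Put $\calQ''=\calQ/\calK$. The same lemma gives an extension
$$
0\rightarrow\calQ'|_{V_0}\rightarrow H\rightarrow\calQ''|_{V_0}\rightarrow0,
$$
together with an isomorphism of extensions $\varphi$ between its two pullbacks to $V_1$.

Let $\calC=\sHom(\calQ'',\calQ')$, a coherent sheaf on $X$. The automorphisms of an extension of $\calQ''|_{V_i}$ by $\calQ'|_{V_i}$ are the maps $1+\psi$ with $\psi\in\Gamma(V_i,\calC)$, and this description is preserved by isomorphisms of extensions. We may therefore write
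$$
\varphi_{02}^{-1}\circ\varphi_{12}\circ\varphi_{01}=1+\xi
$$
for a \v{C}ech $2$-cocycle $\xi\in\Gamma(V_2,\calC)$. Replacing $\varphi$ by $\varphi\circ(1+\psi)$ changes $\xi$ by the coboundary of $\psi$.

Since the $V_i$ are affine, the \v{C}ech complex computes the cohomology of quasi-coherent sheaves on $X$. By \ref{killing}, there is a vector bundle $F$ on $X$ of everywhere positive rank such that $\xi\otimes\id_F$ is a coboundary with values in
$$
\calC\otimes\sEnd(F)=\sHom(\calQ''\otimes F,\calQ'\otimes F).
$$
Now $\xi\otimes\id_F$ is the cocycle attached to the extension $H\otimes F|_{V_0}$ and the isomorphism $\varphi\otimes\id_F$. We can thus modify this isomorphism so that it satisfies the cocycle condition. Then $H\otimes F|_{V_0}$ descends to an $\alpha$-twisted vector bundle on $X$ of everywhere positive rank.
\end{proof}

\begin{proof}[Proof of \emph{\ref{affine descent}}]
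Suppose that $\alpha_W$ is Azumaya; the other implication is clear. We may assume that $X$ is connected. Let $W$ be a torsor under the vector bundle $E$ of rank $r$. By \ref{basic} and \ref{projective descent}, we may replace $X$ by the full flag bundle of $E$ and $W$ by its pullback. Then $E$ has a filtration $0=E_0\subset\cdots\subset E_r=E$ with invertible quotients. Each morphism in the sequence
$$
W=W/E_0\rightarrow W/E_1\rightarrow\cdots\rightarrow W/E_r=X
$$
is a torsor under a line bundle, and each term is noetherian and basic. We conclude by applying \ref{rank one} $r$ times.
\end{proof}

\section{Quotients by Tori}\label{Sec: tori}
This section is devoted to the following statement, which requires no assumption on the characteristic. We will show that, after extracting roots of homogeneous elements, a torsion class comes from the spectrum of the ring of invariants.

\begin{proposition}\label{torus}
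Let $M$ be a free abelian group of finite rank, let $A$ be a finitely generated $M$-graded $\bbZ$-algebra, and let $X=[\Spec A/D(M)]$. Then $\Br(X)=\Br'(X)$.
\end{proposition}

\begin{pg}\label{local}
We first describe the local situation. Let $R$ be the strict henselization of a finitely generated $\bbZ$-algebra at a geometric point, with maximal ideal $\mathfrak{m}$ and residue field $\kappa$. Let $B$ be an $M$-graded ring with $B_0=R$, generated over $R$ by homogeneous elements $x_1,\dots,x_d$. Let $I$ be the set of indices $i$ for which $x_i$ is a unit, and let $\Lambda\subseteq M$ be the subgroup generated by the degrees of these $x_i$. Let $\frn\subseteq B$ be the ideal generated by $\mathfrak{m}$ and the $x_i$ with $i\notin I$.

A multiple of a non-unit is a non-unit, so $\frn\cap R=\mathfrak{m}$. Modulo $\frn$, each monomial in the $x_i$ is zero or a unit. It follows that $B/\frn\simeq\kappa[\Lambda]$, that $\frn$ is the unique maximal homogeneous ideal of $B$, and that $\Lambda$ is the set of degrees of homogeneous units. Put
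$$
Z=[\Spec B/D(M)],\qquad \overline{Z}=[\Spec(B/\frn)/D(M)]\simeq B_\kappa D(M/\Lambda).
$$
\end{pg}

\begin{lemma}\label{local cohomology}
In the situation of \emph{\ref{local}}, we have $\HH^1(Z,\Gm)=M/\Lambda$, and the restriction $\HH^2(Z,\Gm)\rightarrow\HH^2(\overline{Z},\Gm)$ is injective.
\end{lemma}
\begin{proof}
By the graded Nakayama lemma, every invertible graded $B$-module is a shift of $B$. The shift by $m$ is trivial if and only if $m\in\Lambda$. This proves the first assertion.

For the second, let $\calX\rightarrow Z$ be a $\Gm$-gerbe with a section over $\overline{Z}$. The obstructions to extending this section successively over the infinitesimal neighborhoods $Z^{[j]}$ of $\overline{Z}$ lie in the groups $\HH^2(\overline{Z},\frn^j/\frn^{j+1})$. These vanish because diagonalizable groups are linearly reductive. We obtain a compatible system of sections.

Let $\widehat{R}$ be the completion of $R$, and let $\widehat{Z}=Z\times_{\Spec R}\Spec\widehat{R}$. We use two results:
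\begin{enumerate}[(i)]
\item Let $Y$ be a noetherian stack with affine diagonal and affine good moduli space, and let $Y_0\subseteq Y$ be a closed substack with the resolution property, defined by an ideal $\mathcal{I}$. If $\Gamma(Y,\calO_Y)$ is $\Gamma(Y,\mathcal{I})$-adically complete, then $Y$ is coherently complete along $Y_0$ \cite[Theorem 1.6]{AHR}.
\item If a noetherian stack $Y$ is coherently complete along $Y_0$, with infinitesimal neighborhoods $Y^{[j]}$, then $\Hom(Y,Y')\simeq\lim_j\Hom(Y^{[j]},Y')$ for every noetherian stack $Y'$ with affine diagonal (\cite{HR}; see \cite[\S1.7]{AHR}).
\end{enumerate}
By (i), $\widehat{Z}$ is coherently complete along $\overline{Z}$. Applying (ii) to $Y'=\calX$ and to $Y'=Z$, we see that the gerbe becomes trivial on $\widehat{Z}$.

The ring $R$ is excellent, so $\widehat{R}$ is a filtered colimit of smooth $R$-algebras by Popescu's theorem \cite[Tag 07GC]{Stacks}. By \ref{limits}, the gerbe becomes trivial after base change to one of them, say $R'$. There is an $R$-algebra map $R'\rightarrow\widehat{R}\rightarrow\kappa$, which lifts to $R'\rightarrow R$ because $R$ is henselian. Hence the gerbe is trivial.
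\end{proof}

\begin{pg}\label{roots}
Let $A$ and $X$ be as in \ref{torus}. Choose homogeneous generators $a_1,\dots,a_d$ of $A$, of degrees $m_1,\dots,m_d$. For $N\geq1$, put $M_N=\frac{1}{N}M$ and
$$
A^{(N)}=A[x_1,\dots,x_d]/(x_1^N-a_1,\dots,x_d^N-a_d).
$$
We grade this ring by $M_N$, with $\deg x_i=m_i/N$. It is generated by the $x_i$, and its part of degree zero is finitely generated by Gordan's lemma. Consider the morphisms
$$
\pi_N:X_N=[\Spec A^{(N)}/D(M_N)]\rightarrow S_N=\Spec A^{(N)}_0.
$$
For $N\mid N'$, the substitution $x_i\mapsto x_i^{N'/N}$ defines compatible morphisms $X_{N'}\rightarrow X_N$ and $S_{N'}\rightarrow S_N$. Note that $X_1=X$.
\end{pg}

\begin{lemma}\label{root descent}
Let $\alpha\in\HH^2(X,\Gm)$. If $\alpha_{X_N}$ is Azumaya, then so is $\alpha$.
\end{lemma}
\begin{proof}
The morphism $X_N\rightarrow X$ factors through $X'=[\Spec A/D(M_N)]$, and $X_N\rightarrow X'$ is finite, flat, and surjective. By \ref{projective descent}, there is an $\alpha_{X'}$-twisted vector bundle $P$ of everywhere positive rank. Let $E$ be the direct sum of the line bundles on $X'$ attached to a set of representatives for $M_N/M$. Locally on $X$, the morphism $g:X'\rightarrow X$ is the projection from the classifying stack of $D(M_N/M)$, the bundle $E$ is the regular representation, and $g_\ast$ is the functor of invariants. Hence $g_\ast(P\otimes E)$ is an $\alpha$-twisted vector bundle of the same rank as $P$.
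\end{proof}

\begin{lemma}\label{invariants}
Let $\alpha\in\Br'(X)$. Then there exist $N\geq1$ and $\beta\in\Br'(S_N)$ such that $\alpha_{X_N}=\pi_N^\ast\beta$.
\end{lemma}
\begin{proof}
Let $S_\infty=\lim S_N$. Let $\calR^q$ be the colimit of the inverse images of the sheaves $R^q\pi_{N\ast}\Gm$ on the small \'etale site of $S_\infty$. Then $\calR^0=\Gm$. We claim that $\calR^1$ is a sheaf of $\bbQ$-vector spaces and that $\calR^2=0$.

Fix a geometric point $s$ of $S_\infty$. Let $Z_N$ be the base change of $X_N$ to the strict henselization of $S_N$ at the image of $s$. By \ref{limits},
$$
\calR^q_s=\colim_N\HH^q(Z_N,\Gm).
$$
Each $Z_N$ is as in \ref{local}, with grading group $M_N$ and generators $x_i$. Let $I_N$, $\Lambda_N$, $\kappa_N$, and $\overline{Z}_N$ be the associated objects. If $N\mid N'$, then $I_N\subseteq I_{N'}$. Restricting to sufficiently divisible $N$, we may therefore assume that $I_N=I$ is independent of $N$. Then the transition morphisms carry $\overline{Z}_{N'}$ into $\overline{Z}_N$, and $\Lambda_N=\frac{1}{N}\Lambda$, where $\Lambda\subseteq M$ is generated by the $m_i$ with $i\in I$. By \ref{local cohomology},
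$$
\calR^1_s=\colim_NM_N/\Lambda_N=(M/\Lambda)\otimes\bbQ.
$$

Let $b\geq1$ annihilate the torsion of $M/\Lambda$, and put $N'=bN$. To prove that $\calR^2_s=0$, it suffices by \ref{local cohomology} to show that $\HH^2(\overline{Z}_N,\Gm)\rightarrow\HH^2(\overline{Z}_{N'},\Gm)$ is zero. Put $\kappa=\kappa_{N'}$. A $\kappa$-point of $\overline{Z}_{N'}$ and its image in $\overline{Z}_N$ give a factorization
$$
\overline{Z}_{N'}\simeq B_\kappa D(M_{N'}/\Lambda_{N'})\rightarrow B_\kappa D(M_N/\Lambda_N)\rightarrow\overline{Z}_N.
$$
The map $M_N/\Lambda_N\rightarrow M_{N'}/\Lambda_{N'}$ is isomorphic to multiplication by $b$ on $M/\Lambda$, so it factors through the torsion-free quotient. The first arrow therefore factors through $B_\kappa T$ for a torus $T$. Since $\kappa$ is separably closed, every $\Gm$-gerbe over $B_\kappa T$ has a $\kappa$-point, and so is the classifying stack of an extension of $T$ by $\Gm$. Such an extension is a split torus, and hence the extension splits. Thus $\HH^2(B_\kappa T,\Gm)=0$, which proves the claim.

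We now take the colimit of the Leray spectral sequences of the $\pi_N$. By the compatibility of \'etale cohomology with limits \cite[VII.5]{SGA4} and the vanishing of $\calR^2$, we obtain an exact sequence
$$
\HH^0(S_\infty,\calR^1)\xrightarrow{\partial}\HH^2(S_\infty,\Gm)\rightarrow\colim_N\HH^2(X_N,\Gm)\rightarrow\HH^1(S_\infty,\calR^1),
$$
whose outer terms are $\bbQ$-vector spaces. Choose $n\geq1$ with $n\alpha=0$. The image of $\alpha$ in the last term vanishes, so $\alpha$ comes from some $\beta'\in\HH^2(S_\infty,\Gm)$. Moreover, $n\beta'=\partial(\gamma)$ for some $\gamma$. Then $\beta'-\partial(\gamma/n)$ is killed by $n$ and still maps to $\alpha$. It descends to a class $\beta$ with the same two properties on some $S_N$.
\end{proof}

\begin{proof}[Proof of \emph{\ref{torus}}]
Given $\alpha\in\Br'(X)$, choose $N$ and $\beta$ as in \ref{invariants}. Gabber's theorem \cite[II, Theorem 1]{Gab} says that $\Br=\Br'$ for affine schemes, so $\beta$ is Azumaya. Hence $\alpha_{X_N}$ is Azumaya, and we conclude by \ref{root descent}.
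\end{proof}

\section{Brauer Groups and Gerbes}\label{Sec: main}
We now assemble the proof of the main theorem, and then apply it to the resolution property of gerbes.

\begin{proof}[Proof of \emph{\ref{main}}]
Let $\alpha\in\Br'(X)$. By \ref{basic} and \ref{approximation}, we may assume that $X=[U/\GL_n]$ with $U=\Spec A-V(J)$ as in \ref{approximation}. Let $T\subseteq B\subseteq\GL_n$ be the subgroups of diagonal and of upper triangular matrices. The action of $T$ is a $\bbZ^n$-grading of $A$. Choose homogeneous generators $f_1,\dots,f_l$ of $J$, and put
$$
A'=A[y_1,\dots,y_l]/(f_1y_1+\cdots+f_ly_l-1),\qquad\deg y_i=-\deg f_i.
$$
The morphism $\Spec A'\rightarrow\Spec A$ factors through $U$, so we have morphisms
$$
[\Spec A'/T]\xrightarrow{g_1}[U/T]\xrightarrow{g_2}[U/B]\xrightarrow{g_3}X.
$$
They can be described as follows:
\begin{enumerate}[(i)]
\item On $[U/T]$, the $f_i$ define a surjection from a direct sum of line bundles onto the structure sheaf. The morphism $g_1$ is the preimage of the section $1$, so it is a torsor under the kernel, which is a vector bundle.
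\item Let $0=E_0\subset\cdots\subset E_n$ be the tautological flag on $[U/B]$. The morphism $g_2$ parametrizes sections of all the maps $E_i\rightarrow E_i/E_{i-1}$, so it is a torsor under $\bigoplus_i\sHom(E_i/E_{i-1},E_{i-1})$.
\item The morphism $g_3$ is the full flag bundle of the tautological vector bundle on $X$.
\end{enumerate}
All four stacks are noetherian and of positive characteristic, and they are basic by \ref{basic}. The pullback of $\alpha$ to $[\Spec A'/T]$ is Azumaya by \ref{torus}. Applying \ref{affine descent} to $g_1$ and $g_2$, and then \ref{projective descent} to $g_3$, we conclude that $\alpha$ is Azumaya.
\end{proof}

\begin{pg}
The link between the Brauer map and quotient presentations of gerbes is due to Edidin--Hassett--Kresch--Vistoli \cite[3.6]{EHKV}; see also \cite{Mat}. In our setting it yields the following:
\end{pg}

\begin{corollary}
Let $X$ be as in \emph{\ref{main}}, and let $\calX\rightarrow X$ be a $\mu_n$-gerbe, or a $\Gm$-gerbe whose class is torsion. Then $\calX$ has the resolution property. In particular, it is the quotient of a quasi-affine scheme by a general linear group.
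\end{corollary}
\begin{proof}
Applying \ref{main} to the associated class in $\Br'(X)$, we obtain a vector bundle $P$ on $\calX$ of weight one and everywhere positive rank. Tensor powers of $P$ and its dual give such a bundle $P_m$ in every weight $m$. Every quasi-coherent sheaf on $\calX$ is the direct sum of its weight components. If $\calD$ has weight $m$, then $P_m^\vee\otimes\calD$ is pulled back from $X$, so it is a quotient of a direct sum of vector bundles. The surjection $P_m\otimes P_m^\vee\otimes\calD\rightarrow\calD$ shows that the same is true of $\calD$. The last assertion follows from \ref{basic}, since $\calX$ has affine stabilizers.
\end{proof}

\end{document}
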